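# The Bedford–Pinchuk classification without pseudoconvexity

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper determines all bounded domains in $\mathbb C^N$ with real analytic boundary and noncompact automorphism group. No pseudoconvexity is assumed. The same classification is proved for smooth boundaries which are of finite type at the points where orbits accumulate.

Let $\Omega\subset\mathbb C^N$, $N=n+1\ge2$, be a bounded domain with $C^\infty$ boundary $M$ and defining function $r$, negative in $\Omega$. Let $\operatorname{Aut}(\Omega)$ be its group of biholomorphic self-maps. A point of $M$ is an *orbit accumulation point* if it is a limit of points $\varphi_j(w)$, with $w\in\Omega$ and $\varphi_j\in\operatorname{Aut}(\Omega)$. Such points exist exactly when $\operatorname{Aut}(\Omega)$ is noncompact.

Following D'Angelo [D], $M$ is of *finite type* at $q$ if $\operatorname{ord}(r\circ c)/\operatorname{ord}(c-q)$ is bounded over all germs of nonconstant holomorphic curves $c$ through $q$. A compact real analytic hypersurface is of finite type everywhere ([DF], [D]).

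Given positive integers $m_1,\dots,m_n$, put $\operatorname{wt}\alpha=\sum\alpha_j/m_j$. A *polynomial ellipsoid* is a domain
$$
\{(z,\omega)\in\mathbb C^n\times\mathbb C:\ |\omega|^2+P(z)<1\},\qquad P(z)=\sum_{\operatorname{wt}\alpha=\operatorname{wt}\beta=1}c_{\alpha\beta}z^\alpha\bar z^\beta, \tag{0.1}
$$
where $P(z)>0$ for $z\ne0$. It is bounded and has real analytic boundary. Its automorphism group is noncompact, since every automorphism of the disc $|\omega|<1$ lifts to it. It need not be pseudoconvex, as $P=|z_1|^4+|z_2|^4-\frac32|z_1z_2|^2$ shows (see [FIK]).

**Theorem 1.** *Let $\Omega\subset\mathbb C^N$ be a bounded domain with smooth boundary and noncompact automorphism group. If the boundary is of finite type at every orbit accumulation point, then $\Omega$ is biholomorphic to a polynomial ellipsoid.*

**Corollary.** (i) *A bounded domain with real analytic boundary has noncompact automorphism group if and only if it is biholomorphic to a polynomial ellipsoid.*

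(ii) *Let $M\subset\mathbb C^N$ be a compact connected real analytic hypersurface. Either $M$ bounds a domain biholomorphic to a polynomial ellipsoid, or the group of smooth CR automorphisms of $M$ embeds in a compact Lie group.*

Part (ii) follows from (i), because CR automorphisms of $M$ extend to automorphisms of the domain it bounds, by the Bochner–Hartogs theorem.

Baouendi, Ebenfelt and Rothschild [BER1] gave conditions under which local CR automorphisms are determined by finite jets, and raised questions about the groups they form. Lamel, Mir and Zaitsev [LMZ] proved that the real analytic CR automorphisms of a compact real analytic hypersurface in $\mathbb C^N$ form a Lie group. The Corollary identifies the hypersurfaces for which this group can be large.

For strictly pseudoconvex domains, Theorem 1 is the theorem of Wong [W] and Rosay [R]. Bedford and Pinchuk conjectured that the domains (0.1) are the only smoothly bounded ones with noncompact group (see [BP2], [IK]). They proved this for:

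- real analytic pseudoconvex domains in $\mathbb C^2$ [BP1];
- pseudoconvex domains of finite type and Levi corank at most one [BP2];
- convex domains of finite type [BP3];
- all real analytic domains in $\mathbb C^2$ [BP4].

Zimmer obtained the ellipsoids for convex domains whose orbits accumulate on two complex faces [Z1]. He also obtained weighted homogeneous models for pseudoconvex domains of finite type with two orbit accumulation points [Z2].

Among these results only [BP4] allows nonpseudoconvex domains, and it requires $N=2$ and real analyticity. The nonpseudoconvex case is the main content of Theorem 1. We do not remove the hypothesis of finite type. That hypothesis is the conclusion of the Greene–Krantz conjecture as stated in [IK], so Theorem 1 shows that this conjecture implies the whole conjecture of Bedford and Pinchuk.

Without pseudoconvexity one loses the Hopf lemma, the usual normal family arguments for scaling, and the regularity theory of the $\bar\partial$-Neumann problem. Our substitute for the Hopf lemma gives the following estimate, in which $\delta$ is the distance to $M$. It needs no hypothesis on the type.

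**Theorem 2.** *Let $\Omega$ be any bounded domain with smooth boundary, and let $o\in\Omega$. There are $C,\theta>0$ such that*
$$
\delta(w)\,\delta(\varphi(w))\le C\,|\det\varphi'(o)|^\theta\qquad\text{for all }w\in\Omega,\ \varphi\in\operatorname{Aut}(\Omega).
$$

The plan of finding a parabolic flow and studying it at its fixed point is due to Bedford and Pinchuk. We treat the orbits of the flow as stationary discs in the sense of Lempert [L]. Along them we reflect jets of Segre varieties, in the spirit of [DW] and [BER1].

Section 1 contains estimates for analytic discs and the proof of Theorem 2. The flow is constructed in §2, and the reflection is carried out in §3. Theorem 1 is proved in §4, and §5 contains remarks.

## 1. Preliminaries

### 1.1. Notation

We write $\Delta$ for the unit disc, and put
$$
\mathbb H=\{\operatorname{Im}t>0\},\qquad \mathbb H_T=\{\operatorname{Im}t\ge0,\ |t|\ge T\},\qquad \Omega_\eta=\{w\in\Omega:\delta(w)>\eta\}.
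$$
The positive constants $C,c,\varepsilon,\theta$ may change from line to line, and $A\lesssim B$ means $A\le CB$.

Fix $o\in\Omega$. For holomorphic $\varphi:\Omega\to\Omega$ put $J(\varphi)=|\det\varphi'(o)|$. By theorems of H. Cartan [N], $\operatorname{Aut}(\Omega)$ is a Lie group in which the sets $\{J\ge c\}$ are compact. Moreover $J(\varphi_j)\to0$ if and only if $\varphi_j(o)\to M$. Let $\mathcal L\subset M$ be the compact set of accumulation points of the orbit of $o$.

Let $K\subset\Omega$ be compact. Harnack's inequality gives $C,\theta$ such that
$$
|\det\varphi'(w)|\le C|\det\varphi'(w')|^\theta,\qquad w,w'\in K, \tag{1.1.1}
$$
for every holomorphic $\varphi:\Omega\to\Omega$ with nonvanishing Jacobian.

We use two further classical facts.

- *Two-constants theorem.* Given a ball $O\Subset\Omega$, there is $\theta$ such that $\sup_K|F|\le(\sup_O|F|)^\theta$ for all holomorphic $F$ on $\Omega$ with $|F|\le1$.
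- *Phragmén–Lindelöf principle.* Let a function be continuous on $\mathbb H_T$, holomorphic inside, and of polynomial growth. Then a bound $O(|t|^{-a})$ or $o(1)$ on the real axis holds throughout $\mathbb H_T$. This is uniform in families.

### 1.2. Discs near points of finite type

The next lemma is a quantitative form of D'Angelo's proof that finite type is an open condition.

**Lemma 1.2.1.** *Suppose $M$ is of finite type on $\mathcal L$. There are a neighborhood $\mathcal U$ of $\mathcal L$ and $C,\varepsilon>0$ such that every holomorphic $f:\Delta\to\overline\Omega$ with $f(0)\in\mathcal U$ satisfies*
$$
|f'(0)|\le C\,\big(\sup_\Delta\delta\circ f\big)^\varepsilon .
$$
*In particular, a holomorphic map from a connected manifold into $M$ which meets $\mathcal U$ is constant.*

*Proof.* It suffices to work near one point $q\in\mathcal L$. Let the integer $\tau$ bound the type at $q$, and put $k=\tau^N$. A real polynomial $R$ of degree at most $k$ in each of $Z,\bar Z$ can be written
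$$
R=R(0)+2\operatorname{Re}h+|A|^2-|B|^2 .
$$
Here $h$ and the vectors $A,B$ are holomorphic polynomials, vanish at $0$, and depend continuously on $R$. Indeed, if the mixed part of $R$ is $\sum b_\beta(Z)\bar Z^\beta$, take $A_\beta,B_\beta=(b_\beta\pm Z^\beta)/2$.

Let $R_x$ be the Taylor polynomial of $r(x+Z)$ of this bidegree. Take $R=R_q$ and a unitary matrix $U$. The generators of the ideal $(h,A-UB)$ cannot all vanish to order greater than $\tau\operatorname{ord}c$ along a curve $c$, since $r$ would then do so. By [D, Theorem 2.7], the ideal has codimension at most $\tau^N=k$. Codimension is upper semicontinuous and the unitary group is compact. So the same bound holds for all $U$ and all $R$ in a closed ball $\mathcal N$ about $R_q$.

For $R\in\mathcal N$ and a polynomial curve $g$ of degree at most $k$ with $g(0)=0$, put
$$
Q(R,g)=\max\{|\partial^a\bar\partial^b(R\circ g)(0)|:\ a,b\le k,\ a+b>0\}.
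$$
Suppose $Q=0$. Then $h\circ g=O(\zeta^{k+1})$, and the first $k$ Taylor coefficients of $A\circ g$ and of $B\circ g$ have the same Gram matrix. Hence $(A-UB)\circ g=O(\zeta^{k+1})$ for some $U$. If $g'(0)\neq0$, the ideal would have codimension at least $k+1$.

Thus $Q=0$ implies $g'(0)=0$. The Łojasiewicz inequality now gives $|g'(0)|\lesssim Q^\varepsilon$ on bounded sets of $g$.

Apply this to $R_{f(0)}$ and the $k$-jet of $f-f(0)$. All derivatives of $r\circ f$ are uniformly bounded on $\frac12\Delta$. By interpolation, $Q\lesssim(\sup|r\circ f|)^{1/2}$. ∎

### 1.3. A substitute for the Hopf lemma

In this subsection, except in Corollary 1.3.3, $M$ is an arbitrary smooth boundary. There are $\varrho_0,c_0>0$ with the following two properties.

First, to each subset of $\Omega$ of diameter less than $\varrho_0$ corresponds a cone $\Gamma=\{\operatorname{Re}\langle v,\nu\rangle>|v|/4\}$, $|\nu|=1$, such that
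$$
w+v\in\Omega\quad\text{and}\quad\delta(w+v)\ge c_0|v|
$$
for $w$ in the subset and $v\in\Gamma$, $|v|<\varrho_0$. Second, the sets $\Omega_\eta\cap B(w,\varrho)$ are connected for $\eta,\varrho\le\varrho_0$.

Let $\eta\ge0$, and let $\mathcal D$ be open with $\Omega_\eta\subset\mathcal D\subset\Omega$. Let $F$ be holomorphic on $\mathcal D$, with $|F|\le1$. We say that $F$ *has radius $\varrho$ at $w\in\mathcal D$* if its germ at $w$ extends to a holomorphic function on $B(w,\varrho)$ which is bounded by $1$ and agrees with $F$ on $\Omega_\eta\cap B(w,\varrho)$.

**Lemma 1.3.1.** *Let $D\subset\mathbb C$ be a domain, $A\Subset D$ a disc, and $m$ the harmonic measure of $\bar A$ in $D$. Let $f:D\to\mathcal D$ be holomorphic, with image of diameter less than $\varrho_0$. Suppose $F$ has radius $\varrho\le\varrho_0$ on $f(A)$. Then $F$ has radius*
$$
\varrho'=c\,\varrho\,m(\zeta)^{4/3}
$$
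*at $f(\zeta)$, provided $\varrho'\ge C\eta$. The constants depend only on $\Omega$.*

*Proof.* Put $G=B(0,\varrho)$ and $B=\{v\in\Gamma:\eta/c_0<|v|<\varrho\}$. Define $H(\zeta,v)=F(f(\zeta)+v)$ on $D\times B$. On $A\times G$ define $H$ by the same formula, using the given extensions. The two definitions agree on $A\times B$.

The cross theorem for separately holomorphic functions [JP, Theorem 5.4.1] states that such a function extends holomorphically, with the same bound, to
$$
\{(\zeta,v)\in D\times G:\ h_A(\zeta)+h_B(v)<1\}.
$$
Here $h_A=1-m$ and $h_B$ are the relative extremal functions of $A$ in $D$ and of $B$ in $G$.

To estimate $h_B(v)$, put $a=2|v|+\eta/c_0$ and restrict to the line $\sigma\mapsto v+(\sigma+a)\nu$. When $a\ll\varrho$, this line maps the sector $|\arg\sigma|<\pi/3$, $|\sigma|<\varrho/2$, into $B$. The complementary sector has opening $4\pi/3$. Evaluating at $\sigma=-a$ gives $h_B(v)\lesssim(a/\varrho)^{3/4}$.

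Hence $H$ extends to $\{m>m(\zeta)/2\}\times B(0,\varrho')$. Each component of $\{m>m(\zeta)/2\}$ meets $A$. By the identity theorem, $H(\zeta,\cdot)$ therefore extends the germ of $F(f(\zeta)+\cdot)$ at $0$. It agrees with that function on $B\cap B(0,\varrho')$, which is nonempty. Agreement on all of $\Omega_\eta\cap B(f(\zeta),\varrho')$ follows by connectedness. ∎

**Proposition 1.3.2.** *There is $C$, depending only on $\Omega$, with the following property. Let $f:\Delta\to\mathcal D$ be holomorphic, let $\zeta,\zeta'$ be at hyperbolic distance $d$, and put*
$$
\Lambda=C\big(e^d/\delta(f(\zeta))\big)^C .
$$
*If $\eta\le1/\Lambda$, then $|dF(f(\zeta'))|\le\Lambda$.*

*Proof.* By Cauchy's estimates there is $\kappa>0$, depending only on $\Omega$, such that $f$ maps hyperbolic discs of radius $3\kappa$ to sets of diameter less than $\varrho_0$. Put $\delta_0=\min(\delta(f(\zeta)),\varrho_0)$.

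On the hyperbolic disc $A$ of radius $c\delta_0$ about $\zeta$ we have $\delta\circ f\ge\delta_0/2$. So $F$ has radius $\delta_0/4$ on $f(A)$. Apply Lemma 1.3.1 in the concentric disc of radius $3\kappa$. It shows that $F$ has radius $c\delta_0^3$ on the image of the concentric disc of radius $\kappa$.

Now move the center of this disc toward $\zeta'$ in steps of length at most $\kappa$. By the lemma, each step decreases the radius of $F$ by at most a fixed factor. Thus $F$ has radius $c\delta_0^3e^{-Cd}$ at $f(\zeta')$, and Cauchy's estimate finishes the proof. ∎

*Proof of Theorem 2.* Using inscribed balls, choose a disc $l:\Delta\to\Omega$ with $l(0)$ in a fixed compact set, $l(\zeta)=w$, and $1-|\zeta|\gtrsim\delta(w)$. Apply Proposition 1.3.2 with $\eta=0$, $f=\varphi\circ l$ and $\zeta'=0$ to the components of $\varphi^{-1}$. This gives
$$
|\det\varphi'(l(0))|\gtrsim\big(\delta(w)\delta(\varphi(w))\big)^C .
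$$
Now use (1.1.1). ∎

**Corollary 1.3.3.** *Suppose $M$ is of finite type on $\mathcal L$. There is $\varepsilon>0$ with the following property. If $\varphi\in\operatorname{Aut}(\Omega)$ and $J=J(\varphi)$ is small, then $\varphi(\Omega_{J^\varepsilon})\subset B(x,J^\varepsilon)$ for some $x\in M$.*

*Proof.* Put $\eta=J^{\theta/2}$. By Theorem 2, $\delta\circ\varphi\lesssim\eta$ on $\Omega_{\eta/2}$. Lemma 1.2.1 then gives
$$
|\varphi'(w)|\lesssim\eta^\varepsilon/\delta(w)\qquad\text{if }w\in\Omega_\eta\text{ and }\varphi(w)\in\mathcal U .
$$
Each point of $\Omega_\eta$ can be joined to $o$ by a path in $\Omega_\eta$ with $\int ds/\delta\lesssim\log(1/\eta)$. The point $\varphi(o)$ is close to $\mathcal L$. So the image of the path stays in $\mathcal U$ and has length $\lesssim\eta^\varepsilon\log(1/\eta)$. It remains to decrease $\varepsilon$. ∎

## 2. A parabolic flow

From now on the hypotheses of Theorem 1 are in force. For a holomorphic vector field $X$, we denote by $\Phi_t$ its flow in complex time.

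**Theorem 2.1.** *There are a nonzero holomorphic vector field $X$ on $\Omega$, a point $p\in\mathcal L$ and $\varepsilon>0$ with the following properties. In* (ii), (iv) *and* (v)*, $K\subset\Omega$ is any compact set, and the constants other than $\varepsilon$ may depend on $K$.*

(i) *For $t\in\overline{\mathbb H}$, $\Phi_t$ is an injective map of $\Omega$ into itself. For real $t$ it is an automorphism.*

(ii) *$|\det\Phi_t'|\gtrsim(2+|t|)^{-C}$ on $K$, for $t\in\overline{\mathbb H}$.*

(iii) *$\Phi_{is}(\Omega)\subset B(p,Cs^{-\varepsilon})$ for $s>0$.*

(iv) *$J(\Phi_t)\to0$ as $t\to\pm\infty$, and $|\Phi_t-p|\lesssim J(\Phi_t)^\varepsilon$ on $K$ for real $t$.*

(v) *$|(\Phi_t')^{-1}|\lesssim(2+|t|)^{8/3}$ on $K$ for real $t$.*

*Proof of* (i). Choose automorphisms $\varphi_j$ with $J_j=J(\varphi_j)\to0$. Let $x_j\in M$ and $\varepsilon$ be given by Corollary 1.3.3. Let $ie_j$ be the inward unit normal at $x_j$, and put
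$$
\varrho_j=J_j^{\varepsilon/2},\qquad T_j=(\log J_j)^2,\qquad \mathcal D_j=\varphi_j^{-1}(B(x_j,\varrho_j))\supset\Omega_{J_j^\varepsilon}.
$$
Fix a closed ball $B_0\subset\Omega$ about $o$. Choose $\lambda_j>0$ so that the vector field $V_j=\lambda_j\varphi_j^*e_j$ satisfies $\sup_{B_0}|V_j|=1$. Since $|\varphi_j'|\lesssim J_j^\varepsilon$ on $B_0$, we have $\lambda_j\lesssim J_j^\varepsilon$. The flow of $V_j$ is
$$
\Psi_j(t,w)=\varphi_j^{-1}\big(\varphi_j(w)+t\lambda_je_j\big).
$$
Near $x_j$ the normal to $M$ varies by $O(\varrho_j)$. Therefore
$$
\Psi_j(t,w)\text{ is defined for }w\in\mathcal D_j,\quad |t|\le2T_j,\quad \operatorname{Im}t\ge C\varrho_j|t|. \tag{2.1}
$$
Note that $\varrho_jT_j\to0$.

We show that the $V_j$ are locally bounded, by a device of Bochner and Montgomery [BM]. For small $s\geq0$ we have $|\Psi_j(is,w)-w|\le s$ on a fixed ball. By (2.1) and the two-constants theorem, $\Psi_j(is,\cdot)-\mathrm{id}$ and its derivative are $O(s^\theta)$ on any given compact set, uniformly for large $j$. The identity
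$$
\Psi_j(is,w)-w=i\Big(\int_0^s\Psi_j'(is',w)\,ds'\Big)V_j(w),
$$
used for one small $s$, bounds $V_j$ on that set. Passing to a subsequence, $V_j\to X$ on $\Omega$, and $\sup_{B_0}|X|=1$.

Thus $\Psi_j$ is defined on $K$ for $|t|\le2c_K$, for some $c_K>0$. By (2.1), it is then defined on $K$ for $\operatorname{Im}t>-c_K$, $|t|<T_j$, when $j$ is large. A subsequence converges to holomorphic maps $\Phi_t:\Omega\to\overline\Omega$, $t\in\overline{\mathbb H}$.

For small $t$, the map $\Phi_t$ is the flow of $X$ near $o$. It is therefore injective on $\Omega$, by Hurwitz's theorem. Hence it is open and maps $\Omega$ into $\Omega$. The law $\Phi_{t+s}=\Phi_t\circ\Phi_s$ passes to the limit for small $s$, and (i) follows.

*Proof of* (ii). Let $f_j(t)=\Psi_j(t,o)$. It maps $\{\operatorname{Im}t>-c,\ |t|<T_j\}$ into $\mathcal D_j$. If $t\in\overline{\mathbb H}$ and $|t|\le T_j/2$, the hyperbolic distance from $0$ to $t$ in this region is $\lesssim\log(2+|t|)$. Consider the harmonic function
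$$
u_j(t)=-\log|\det\Psi_j'(t,o)|=\log|\det\varphi_j'(f_j(t))|-\log J_j .
$$
Proposition 1.3.2, applied to the components of $\varphi_j$, gives $u_j\lesssim\log(1/J_j)$ on the half-disc of radius $T_j/2$.

For real $t$ with $|t|\le T_j/2$, the map $F=\Psi_j(i-t,\cdot)$ is defined on $\mathcal D_j$, by (2.1). Proposition 1.3.2 with $\eta=J_j^\varepsilon$ gives $|F'(f_j(t))|\lesssim(2+|t|)^C$. Near $o$ we have $F\circ\Psi_j(t,\cdot)=\Psi_j(i,\cdot)$, and the right side converges to $\Phi_i$. Hence $u_j(t)\le C\log|t+2i|$ on the real diameter of the half-disc.

By the maximum principle,
$$
u_j(t)\le C\log|t+2i|+C|t|\,\frac{\log(1/J_j)}{T_j}.
$$
In the limit, $u(t)=-\log J(\Phi_t)$ satisfies $u\le C\log|t+2i|$. With (1.1.1), this proves (ii).

*Proof of* (iii). The function $u$ is bounded below and grows at most logarithmically, so it is the Poisson integral of its boundary values. By Cauchy's estimate in $t$,
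$$
\Phi_{is}'(w)X(w)=X(\Phi_{is}(w))=O(1/s).
$$
Taking $w$ with $X(w)\neq0$ and using (1.1.1), we get
$$
u(is)\ge c\log s-C. \tag{2.2}
$$
So $u$ is unbounded on $\mathbb R$, and the group $\{\Phi_t\}_{t\in\mathbb R}$ is not relatively compact. A one-parameter subgroup of a Lie group is either relatively compact or proper. Hence $J(\Phi_t)\to0$ as $t\to\pm\infty$.

Let $w\in\Phi_{is}(\Omega)$ and $\eta=\delta(w)$. By Cauchy's estimate, $|\Phi_\tau(w)-w|\le\eta/2$ for real $\tau$ with $|\tau|\le R=c\eta s$. Theorem 2 gives $u(\tau)\le C+C\log(1/\eta)$ for these $\tau$. If $R\ge2$, the Poisson formula gives a bound of the same form for $u(i\sqrt R)$. By (2.2), $R\lesssim\eta^{-C}$. In all cases, therefore, $\delta\lesssim s^{-\varepsilon}$ on $\Phi_{is}(\Omega)$.

Apply Lemma 1.2.1 to the disc $\tau\mapsto\Phi_\tau(w)$, $|\tau|<s/2$. With a new $\varepsilon$, we obtain
$$
|X|\lesssim s^{-1-\varepsilon}\quad\text{on }\Phi_{is}(\Omega)\cap\mathcal U .
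$$
Let $\mathcal U'\Subset\mathcal U$ be a neighborhood of $\mathcal L$, and let $s$ be large. If $w\in\Phi_{is}(\Omega)\cap\mathcal U'$, the ray $\Phi_{iy}(w)$, $y\ge0$, stays in $\mathcal U$ and has length $\lesssim s^{-\varepsilon}$.

Such points $w$ exist arbitrarily close to $\mathcal L$. Indeed, by Corollary 1.3.3 we may take $\Phi_t(\Phi_{is}(o))$ with $t$ real and large. By Vitali's theorem, $\Phi_{iy}$ converges on $\Omega$ as $y\to\infty$. The limit maps $\Omega$ into $M$ and meets $\mathcal U$, so it is a constant $p$. Letting $s\to\infty$ shows that $p\in\mathcal L$.

The connected set $\Phi_{is}(\Omega)$ meets $\mathcal U'$, and does so only within $B(p,Cs^{-\varepsilon})$. This proves (iii).

*Proof of* (iv). By (ii) and the inverse function theorem, $\delta(\Phi_{is}(o))\gtrsim(2+s)^{-C}$. Let $t$ be real, with $J=J(\Phi_t)$ small. For a small fixed $c$ and $s=J^{-c}$, Corollary 1.3.3 applies both to the points of $K$ and to $\Phi_{is}(o)$. Since $\Phi_t(\Phi_{is}(o))\in\Phi_{is}(\Omega)$, (iv) follows from (iii).

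*Proof of* (v). Let $w\in K$ and $f(\tau)=\Phi_\tau(w)$. By (iv) and Phragmén–Lindelöf, $f(\tau)\to p$ as $\tau\to\infty$ in $\operatorname{Im}\tau>-c$, uniformly in $w$. So Lemma 1.3.1 applies on $D=\{\operatorname{Im}\tau>-c,\ |\tau|>T_0\}$ for large $T_0$. We take $\eta=0$, a fixed disc $A$, and for $F$ the components of $\Phi_{-t}$. For large real $t$ we have $m(t)\gtrsim t^{-2}$. Since $\Phi_{-t}'(f(t))=\Phi_t'(w)^{-1}$, (v) follows. ∎

## 3. Reflection along the orbits

### 3.1. A regular piece of the boundary

We need regularity of the flow only near one boundary point.

**Lemma 3.1.1.** *There are $T>0$, a compact set $K\subset\Omega$, and a set $B$, the intersection of $\overline\Omega$ with a small closed ball centered on $M$, with the following properties.*

(a) *$M\cap B$ is Levi nondegenerate, $X$ is smooth on $B$, and $\partial r(X)\ne0$ on $M\cap B$.*

(b) *$\Phi_t(w)$ extends smoothly to $\mathbb H_T\times B$, with bounded derivatives of each order. For real $t$ it maps $M\cap B$ into $M$.*

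(c) *For $t\in\mathbb H_T$,*
$$
\sup_B|\Phi_t-p|\lesssim\sup_K|\Phi_t-p|,\qquad \sup_B|(\Phi'_t)^{-1}|\lesssim\sup_K|(\Phi'_t)^{-1}|.
$$

*Proof.* Levi nondegenerate points are dense in $M\cap\mathcal U$. Otherwise an open piece would be foliated by complex manifolds [F], contrary to Lemma 1.2.1.

Suppose $X$ is smooth up to a Levi nondegenerate open piece of $M$. Then $\partial r(X)$ cannot vanish identically there. If it did, applying CR vector fields would give $X=0$ on that piece, and hence $X\equiv0$.

*Case 1: $\Omega$ is not pseudoconvex.* Let $x$ be a point where the Levi form has a negative eigenvalue. By the Hartogs–Lewy theorem, all holomorphic functions on $\Omega$ extend to a fixed ball about $x$. The extensions are bounded by their suprema on a fixed compact set $K\subset\Omega$.

Apply this to $X$, to $\Phi_t-p$ and to the entries of $(\Phi_t')^{-1}$. For real $t$, the map $\Phi_t$ is then a local biholomorphism near $x$ which preserves $M$ and its sides, and $\Phi_t(x)\to p$. So there are points with a negative Levi eigenvalue in $\mathcal U$. Choose one of them which is Levi nondegenerate and satisfies $\partial r(X)\ne0$. All the assertions follow from the extension property at that point, Cauchy's estimates, and $\partial_t\Phi_t=\Phi_t'X$.

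*Case 2: $\Omega$ is pseudoconvex.* Catlin's subelliptic estimate at $p$ [C] gives pseudolocal estimates for the Bergman projection [Be]. Hence the Bergman kernel $\mathcal K(w,b)$ and its $\bar b$-derivatives are smooth in $w$ up to $M$ near $p$.

The vectors $(\mathcal K(p,b),\partial_w\mathcal K(p,b))$, $b\in\Omega$, span $\mathbb C^{N+1}$. Indeed, as in [BL], every polynomial is the projection of a function vanishing to high order on $M$. Such a function is a limit of compactly supported ones in a high Sobolev norm. So a linear relation among these vectors would annihilate the $1$-jets at $p$ of all polynomials.

Differentiate the transformation law of $\mathcal K$ under $\Phi_t$ at $t=0$. This shows that
$$
X_w\mathcal K(w,b)+\mathcal K(w,b)\operatorname{div}X(w)
$$
is smooth up to $M$ near $p$, for each $b$. Hence so is $X$, and $X(p)=0$.

Extend $X$ smoothly across $M$, and let $\psi_s$ be the real flow of $iX$ near $p$. Choose $B$ near $p$ satisfying (a). For a small $s>0$, the set $K=\psi_s(B)$ is a compact subset of $\Omega$. For $t\in\mathbb H_T$ with $T$ large, $\Phi_t(K)$ is close to $p$. By uniqueness of integral curves,
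$$
\Phi_t=\psi_{-s}\circ\Phi_t\circ\psi_s\quad\text{on }B\cap\Omega .
$$
This gives (b) and (c). ∎

The real flow of $X$ is tangent to $M\cap B$, and that of $iX$ points inward. Hence the points $\Phi_{is}(x)$, with $x\in M\cap B$ and $s>0$ small, fill out a subset of $\Omega$ which contains a ball $O$.

### 3.2. The rate of convergence to the fixed point

Choose affine coordinates $Z=(z,\omega)$ vanishing at $p$, and normalize $r$ so that $r=-\operatorname{Im}\omega+O(|Z|^2)$. For $x\in M\cap B$ and $t\in\mathbb H_T$ put
$$
\gamma(t)=\Phi_t(x),\qquad \xi(t)=-2i\,\partial r(x)\circ\Phi_t'(x)^{-1}.
$$
The covector $\xi(t)$ is holomorphic in $t$ and of polynomial growth. For real $t$ it is a positive multiple of $-2i\,\partial r(\gamma(t))$. Moreover,
$$
\xi(t)(\gamma'(t))=-2i\,\partial r(X)(x)\neq0. \tag{3.2.1}
$$

**Proposition 3.2.1.** *As $t\to\infty$ in $\overline{\mathbb H}$, uniformly in $x\in M\cap B$,*
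$$
\xi(t)=h(t)\,(d\omega+o(1)),\qquad |h(t)|=|t|^{2+o(1)} .
$$
*There is $\varepsilon>0$ such that $\Phi_t-p=O(|t|^{-\varepsilon})$ for $t\in\mathbb H_T$, uniformly on $B$ and on each compact subset of $\Omega$.*

*Proof.* Put $h=\xi(\partial/\partial\omega)$. On the real axis, $\xi/h\to d\omega$ and $\arg h\to0$, uniformly in $x$. Enlarge $T$. Let $\vartheta$ be $\arg h$ multiplied by a cutoff which vanishes for $|t|\le T$ and equals $1$ for $|t|\ge2T$. The function $\vartheta$ is uniformly Lipschitz, because $\gamma'$ is bounded.

The function
$$
k(t)=\frac1\pi\int_{\mathbb R}\vartheta(s)\Big(\frac1{s-t}-\frac s{1+s^2}\Big)ds
$$
is holomorphic in $\mathbb H$ and has imaginary part $\vartheta$ on $\mathbb R$. Since $\vartheta\to0$, we have $k=o(\log|t|)$ in $\overline{\mathbb H}$.

Thus $g=he^{-k}$ is positive for real $t$ with $|t|\ge2T$. By reflection, $g$ extends holomorphically to $|t|>2T$, with polynomial growth. It follows that $g\sim c(x)t^m$ at infinity, where $c(x)>0$ and $m$ is an *even* integer.

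By Theorem 2.1(v) and Lemma 3.1.1(c), $m\le8/3$. By Phragmén–Lindelöf, $\xi/h\to d\omega$ in $\overline{\mathbb H}$. Since $\gamma'(is)=O(1/s)$, equation (3.2.1) gives $m\ge1$. Hence $m=2$.

The functions $g/t^2$ are holomorphic at infinity and depend continuously on $x$. Since $M\cap B$ is compact, the estimates are uniform in $x$.

For large real $t$ we now have $\sup_K|(\Phi_t')^{-1}|\gtrsim|t|$, by Lemma 3.1.1(c). So $J(\Phi_t)\lesssim|t|^{-c}$, by (1.1.1). The last assertion follows from Theorem 2.1(iv), Phragmén–Lindelöf and Lemma 3.1.1(c). ∎

### 3.3. Asymptotic expansions

We pass to formal normal coordinates at $p$ ([BER2, §4.2]), tangent to the coordinates above. In them, the Taylor series of $-2ir$ is a unit, equal to $1$ at $0$, times $R(Z,\bar Z)$, where
$$
R(Z,\zeta)=\omega-\tau-\sum_{\alpha\ne0}z^\alpha\bar q_\alpha(\zeta),\qquad \zeta=(\chi,\tau),\qquad q_\alpha(0,\omega)=0. \tag{3.3.1}
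$$
We also put $q_0=\omega$.

Let $I\subset\mathbb C[[z]]$ be the ideal generated by the $q_\alpha(z,0)$, $\alpha\neq0$. It has finite codimension. Otherwise a formal curve $(z(s),0)$ would have infinite order of contact with $M$.

With $\varepsilon$ as in Proposition 3.2.1, fix $L_0\ge3/\varepsilon$ so large that $I$ contains all monomials of degree $L_0$ and is generated by the $q_\alpha(z,0)$ with $0<|\alpha|\le L_0$.

For a large integer $L$, we truncate at degree $L$ the change of coordinates, the series $q_\alpha$, and the sum in (3.3.1). Then $(z,\omega)$ are holomorphic coordinates near $p$, and $z,\omega,q_\alpha$ are polynomials in the original coordinates. The identity for $r$ holds up to a smooth error vanishing to order $L+1$. Increasing $L$ changes $q_\alpha\circ\Phi_t$ by $O(|t|^{-\varepsilon L})$.

**Proposition 3.3.1.** *Let $L$ be sufficiently large and $|\alpha|\le L_0$. There are holomorphic functions $a_\alpha,b_\alpha$ on $\Omega$ such that*
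$$
q_\alpha\circ\Phi_t=\frac{a_\alpha}t+\frac{b_\alpha}{t^2}+O(|t|^{-3}),\qquad t\to\infty\text{ in }\overline{\mathbb H}, \tag{3.3.2}
$$
*locally uniformly on $\Omega$. Such an expansion also holds uniformly on $M\cap B$.*

*Proof.* **Step 1: Segre jets.** Let $x'\in M$ be near $p$. The holomorphic part of the Taylor series of $r$ at $x'$ vanishes on a formal graph
$$
\omega=\sum_\beta S_\beta(x')(z-z(x'))^\beta .
$$
This graph is unchanged if $r$ is multiplied by a smooth nonvanishing function. For $\beta\ne0$, the coefficient $S_\beta$ is a polynomial in $1/r_\omega$ and the derivatives of $r$ of order at most $|\beta|$.

The corresponding graph for $R$ is $\omega=\sum_\alpha z^\alpha\overline{q_\alpha(x')}$, with $\alpha=0$ included. Its Taylor coefficients at $z(x')$ differ from the $S_\beta(x')$ by smooth functions vanishing to order $L+1-|\beta|$ at $p$. Re-expanding at $z=0$, we obtain
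$$
\overline{q_\alpha(x')}=\sum_{\beta\ge\alpha,\ |\beta|\le L}\binom\beta\alpha S_\beta(x')(-z(x'))^{\beta-\alpha}+e_\alpha(x'), \tag{3.3.3}
$$
where $e_\alpha$ is smooth and vanishes to order $L+1-|\alpha|$ at $p$.

For real $t$, the graph at $\gamma(t)$ is the image of the graph at $x$ under the Taylor series of $\Phi_t$ at $x$. This image makes sense for all $t\in\mathbb H_T$, after $T$ is enlarged. Its coefficients are polynomials in the Taylor coefficients of $\Phi_t$, in $1/\det\Phi_t'(x)$, and in $1/\xi(t)(\partial/\partial\omega)$.

By Theorem 2.1(ii), Lemma 3.1.1 and Proposition 3.2.1, $S_\beta(\gamma(t))$ therefore extends to a holomorphic function $S_\beta(t)$ on $\mathbb H_T$ of polynomial growth. This function is bounded on the real axis, and hence on $\mathbb H_T$.

**Step 2: reflection.** Fix $m\ge2$, and take $L$ with $\varepsilon(L-L_0)\ge m+4$. Put $f=q_\alpha\circ\gamma$. By (3.3.3), there is a bounded holomorphic function $G$ on $\mathbb H_T$ such that
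$$
f=\bar G+e\quad\text{on the real axis},\qquad e,e'=O(|t|^{-m-4}).
$$
Consider the function equal to $f(t)$ in the upper half-plane and to $\overline{G(\bar t)}$ in the lower one. Its jump across the real axis is $e$.

Cut off $e$ so that it is supported in $|t|>T$ and unchanged for $|t|\ge2T$. Subtract its Cauchy integral. The result is bounded and holomorphic for $|t|>2T$, and hence holomorphic at infinity. Also
$$
\int\frac{e(s)\,ds}{s-t}=-\sum_{k=1}^{m+1}t^{-k}\int s^{k-1}e(s)\,ds+t^{-m-1}\int\frac{s^{m+1}e(s)}{s-t}\,ds .
$$
The last integral is bounded on $\overline{\mathbb H}$, since its density is integrable and Lipschitz. As $f(\infty)=0$, we conclude that
$$
q_\alpha\circ\Phi_t=\sum_{k=1}^mc_kt^{-k}+O(|t|^{-m-1}) \tag{3.3.4}
$$
uniformly on $M\cap B$. Replacing $t$ by $t+is$ gives such an expansion on the ball $O$, with holomorphic coefficients.

**Step 3: propagation.** Let $U\Subset\Omega$ be a connected open set containing $O$. Let $\theta$ be the two-constants exponent for $O$ and $\bar U$. Choose $m$ with $\theta(m+1)\ge7/2$, and choose $L$ as in Step 2. Put $f_t=q_\alpha\circ\Phi_t$ and
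$$
(D_kf)_t=f_{2t}-2^{-k}f_t .
$$
By (3.3.4), $g=D_0\cdots D_mf$ is $O(|t|^{-m-1})$ on $O$. It is bounded on $\Omega$, so it is $O(|t|^{-7/2})$ on $U$.

By partial fractions in the operator $t\mapsto2t$, the function $f$ is a linear combination of functions $f^k$, $0\le k\le m$, with $D_kf^k=g$. Sum these recurrences along the sequences $t,2t,4t,\dots$. This gives, on $U$,
$$
f_t=\sum_{k=0}^3c_k(t,\cdot)\,t^{-k}+O(|t|^{-7/2}),
$$
where the $c_k(t,\cdot)$ are holomorphic on $U$ and $c_k(2t,\cdot)=c_k(t,\cdot)$.

On $O$ these coefficients agree with those of (3.3.4). By the identity theorem they are independent of $t$, and $c_0=0$. This proves (3.3.2) on $U$ for the present $L$.

Finally, any $L$ with $\varepsilon(L-L_0)\ge6$ works for all $U$, since increasing it changes $f_t$ by $O(|t|^{-3})$. ∎

We fix such an $L$ from now on. The group law and (3.3.2) give
$$
a_\alpha\circ\Phi_s=a_\alpha,\qquad b_\alpha\circ\Phi_s=b_\alpha-sa_\alpha . \tag{3.3.5}
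$$
In particular, $a_\alpha$ and $b_\alpha$ extend smoothly to $B$. Their boundary values are the coefficients of the expansion on $M\cap B$.

## 4. Proof of Theorem 1

### 4.1. A rigid form for the domain

**Lemma 4.1.1.** *The function $a_0$ is a negative constant.*

*Proof.* By (3.3.1) and (3.3.2),
$$
(1+o(1))\,r\circ\Phi_t=-\operatorname{Im}(a_0/t)+O(|t|^{-1-\varepsilon}),\qquad t\in\overline{\mathbb H}.
$$
Since $r<0$ in $\Omega$, the function $a_0$ is real and nonpositive. Being holomorphic, it is constant.

Let $x\in M\cap B$. Denote by $S_1,\dots,S_n$ the coefficients $S_\beta$ with $|\beta|=1$. Comparison with the graph for $R$, together with (3.3.2), gives $S_j(t)=O(1/|t|)$ on the real axis. The same bound then holds on $\mathbb H_T$.

The covector $\xi$ is proportional to $d\omega-\sum S_j\,dz_j$, and $(z\circ\gamma)'(is)=O(s^{-1-\varepsilon})$. So (3.2.1) and Proposition 3.2.1 give
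$$
|(\omega\circ\gamma)'(is)|=s^{-2+o(1)} .
$$
If $a_0$ were zero, this derivative would be $O(s^{-3})$. ∎

Multiply $X$ by a positive constant so that $a_0=-1$. Put
$$
W=b_0,\qquad a=(a_\alpha)_{0<|\alpha|\le L_0}.
$$
By (3.3.5), $XW=1$ and $Xa=0$. Since $\partial_\omega q_\alpha(0)=0$ for $\alpha\ne0$, we also have
$$
t\,q_\alpha(z\circ\Phi_t,0)\to a_\alpha,\qquad 0<|\alpha|\le L_0. \tag{4.1.1}
$$

**Proposition 4.1.2.** *There is a Hermitian form $P=\sum h_{\alpha\beta}a_\alpha\bar a_\beta$ such that, as $t\to+\infty$,*
$$
t^2\,r\circ\Phi_t\to\rho:=P-\operatorname{Im}W
$$
*locally uniformly on $\Omega$. The function $\rho$ is negative on $\Omega$. The map $(W,a)$ is an immersion outside a proper analytic subset.*

*Proof.* The series $R(Z,\bar Z)$ is a unit times a real series. Therefore, as formal series,
$$
R(Z,\zeta)=u(Z,\zeta)\Big(\tau-\omega-\sum_{\alpha\neq0}\chi^\alpha q_\alpha(Z)\Big)
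$$
for some unit $u$. Put $\omega=0$. Taking $\chi=0$ shows that $u(z,0;0,\tau)=-1$. Modulo $I$ we thus have
$$
\sum_{\alpha\ne0}z^\alpha\bar q_\alpha(\zeta)\equiv-\tau\,\big(1+u(z,0;\zeta)\big)=\tau\,O(|\zeta|).
$$
This is an identity with values in the finite dimensional algebra $\mathbb C[[z]]/I$. It survives truncation up to an error $O(|\zeta|^{L+1})$.

Substitute $\zeta=\overline{\Phi_t(w)}$, multiply by $t$, and let $t\to+\infty$. We find that
$$
A_w(z)=\sum_{0<|\alpha|\le L_0}z^\alpha\,\overline{a_\alpha(w)}\in I .
$$
By (4.1.1), if a polynomial $A$ lies in $I$, then $t\,A(z\circ\Phi_t)$ converges to a linear combination of the components of $a$. The limit depends linearly on $A$.

On the other hand, (3.3.1) and (3.3.2) give
$$
t^2R(\Phi_t(w),\overline{\Phi_t(w)})=2i\operatorname{Im}W(w)-t\,A_w(z(\Phi_t(w)))+o(1).
$$
Hence $t^2r\circ\Phi_t\to P-\operatorname{Im}W$, where $P$ is sesquilinear in $a$. Since $P$ is real valued, the form may be taken Hermitian.

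We have $\rho\le0$ and $\rho\circ\Phi_s=\rho-\operatorname{Im}s$. Every point of $\Omega$ lies in $\Phi_{is}(\Omega)$ for some $s>0$, so $\rho<0$.

The same computation applies on $M\cap B$ and gives $\rho=0$ there. As $X\rho\ne0$, the function $\rho$ is a defining function for $M\cap B$. Its Levi form $\partial\bar\partial P$ is nondegenerate, so $da$ has rank $n$ there. Since $Xa=0$ and $XW=1$, the map $(W,a)$ is an immersion near $M\cap B$, and hence generically. ∎

**Proposition 4.1.3.** *Let $V_t=\Phi_t^*(\partial/\partial\omega)$. As $t\to+\infty$, locally uniformly on $\Omega$,*
$$
\frac{V_t}{t^2}\to X,\qquad \frac{V_t-(V_tW)X}{t}\to E,
$$
*where $E$ is a holomorphic vector field with $EW=0$, $Ea=a$ and $[E,X]=0$.*

*Proof.* We have $V_t(\omega\circ\Phi_t)=1$, and $V_t(q_\alpha\circ\Phi_t)=o(1)$ for $\alpha\ne0$. The expansion (3.3.2) may be differentiated, by Cauchy's estimates. It gives
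$$
V_tW=t^2+O(|V_t|/t),\qquad V_ta_\alpha+\frac{V_tb_\alpha}t=o(t)+O(|V_t|/t^2).
$$
Work on a compact set where $(W,a)$ is an immersion. These equations give first $V_t=O(t^2)$, and then $V_t=t^2X+O(t)$. By (3.3.5), $V_tb_\alpha=-t^2a_\alpha+O(t)$. Hence $V_ta_\alpha=ta_\alpha+o(t)$.

This proves both limits outside a proper analytic subset. By the maximum principle they hold everywhere. The bracket $[E,X]$ annihilates $W$ and $a$, so it vanishes. ∎

**Proposition 4.1.4.** *There is a connected complex manifold $Y$ of dimension $n$, to which $a$, $P$ and $E$ descend, and a biholomorphism*
$$
\Xi:\{(y,W)\in Y\times\mathbb C:\ \operatorname{Im}W>P(y)\}\to\Omega
$$
*under which $X$ corresponds to $\partial/\partial W$.*

*Proof.* We first show that $\Phi_{is}(\Omega)=\{\rho<-s\}$ for $s>0$. The right side contains the left side. It is connected, since its points flow into the left side under $\Phi_{iy}$, $y\geq0$.

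Let $e$ be the unit vector in the $\omega$-direction of our coordinates. By Proposition 4.1.2,
$$
r\big(\Phi_t(w)-ist^{-2}e\big)=t^{-2}\big(\rho(w)+s+o(1)\big).
$$
So the injective maps $w\mapsto\Phi_{-t}(\Phi_t(w)-ist^{-2}e)$ are defined on any compact subset of $\{\rho<-s\}$ for large $t$. They are the flows of $V_t/t^2$ at time $-is$. Hence they converge to $\Phi_{is}^{-1}$ on $\Phi_{is}(\Omega)$.

By the theorems of Vitali and Hurwitz, they converge on $\{\rho<-s\}$ to an injective map into $\overline\Omega$. This map is open, so its values lie in $\Omega$. By the identity theorem it is a right inverse of $\Phi_{is}$. This proves the claim.

The sets $Y_s=\{W=is\}\subset\Omega$ are complex hypersurfaces transverse to $X$. For $s<s'$, the map $\Phi_{i(s'-s)}$ identifies $Y_s$ with $Y_{s'}\cap\{P<s\}$. Let $Y$ be the increasing union of the $Y_s$ under these identifications.

Send $w\in\Omega$ to the pair $(\Phi_{is-W(w)}(w),W(w))$, with $s$ large. By the claim, this is a biholomorphism onto $\{\operatorname{Im}W>P(y)\}$. Its inverse is $\Xi$. ∎

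### 4.2. Completeness of the base

The map $q(z,0)=(q_\alpha(z,0))_{0<|\alpha|\le L_0}$ is finite at $0$. Choose a linear map $\ell$ to $\mathbb C^n$ whose kernel meets the tangent cone of the image only at $0$. Then $|q(z,0)|\lesssim|\ell q(z,0)|$ near $0$. Put
$$
\pi=\ell a:Y\to\mathbb C^n .
$$
By (4.1.1), $|a|\lesssim|\pi|$. So $P$ is bounded wherever $\pi$ is bounded. Also $(\omega,\ell q)$ is a finite map germ at $p$; let $d$ be its multiplicity.

From (3.3.2), as $t=is\to\infty$, locally uniformly on $Y$,
$$
\omega(\Xi(y,t))=-1/t+O(|t|^{-3}),\qquad t\,\ell q(\Xi(y,t))\to\pi(y). \tag{4.2.1}
$$

**Proposition 4.2.1.** *The map $\pi$ is proper and has finite fibers.*

*Proof.* Suppose $y_k$ leaves every compact subset of $Y$, while $P(y_k)\le C$. Any limit of the discs $\Xi(y_k,\cdot)$, defined on $\operatorname{Im}W>C$, lies in $M$, because $\Xi$ is a homeomorphism. By Theorem 2.1(iii) the limit meets $\mathcal U$, so it is constant. Therefore
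$$
\partial_W\Xi(y_k,W)\to0\qquad\text{for }\operatorname{Im}W>C. \tag{4.2.2}
$$

Let $A$ be an irreducible component of a fiber of $\pi$. For large $s$, the map $\partial_W\Xi(\cdot,is)$ is holomorphic and nowhere zero on $A$. By (4.2.2) it tends to zero at infinity. The maximum principle forces $A$ to be compact. Since $\Xi(\cdot,is)$ is injective and holomorphic, $A$ is a point. Thus $\pi$ has discrete fibers.

By (4.2.1), the maps
$$
(y,W)\mapsto\big(t^2(\omega+1/t),\ t\,\ell q\big)\circ\Xi(y,t+W)
$$
converge to $(W,\pi(y))$ as $t=is\to\infty$. Each of them takes every value at most $d$ times on a given compact set, because $\Xi$ is injective. By Rouché's theorem, each fiber of $\pi$ has total multiplicity at most $d$.

Let $U\subset\mathbb C^n$ be the set on which the total multiplicity is maximal. It is open, and $\pi$ is proper over it. Fix a ball $B'\subset\mathbb C^n$ meeting $U$. For $t=is$ with $s$ large, put
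$$
g_t(y)=t^2\,\partial_W(\omega\circ\Xi)(y,t),\qquad N_t(c)=\prod_{\pi(y)=c}g_t(y),\quad c\in U\cap B',
$$
the product being taken with multiplicities.

The function $g_t$ is bounded on $\pi^{-1}(B')$, and by (4.2.2) it tends to zero at infinity of $Y$ within this set. As $c$ approaches a point of $B'\cap\partial U$, at least one preimage of $c$ escapes to infinity. So $N_t(c)\to0$. By Radó's theorem [N], $N_t$ extended by zero is holomorphic on $B'$.

By (4.2.1), $N_t\to1$ locally uniformly on $U\cap B'$ as $s\to\infty$. In particular, $B'\setminus U$ lies in a proper analytic subset of $B'$. The maximum principle then gives $N_t\to1$ on all of $B'$. Hence $B'\subset U$. Since $B'$ was arbitrarily large, $U=\mathbb C^n$. ∎

### 4.3. End of the proof

Since $E\pi=\pi$ and $\pi$ is proper, $E$ has a flow $e^{sE}$ on $Y$ for all $s\in\mathbb C$. It satisfies $\pi\circ e^{sE}=e^s\pi$.

As $\operatorname{Re}s\to-\infty$, each trajectory converges to a point of the finite set $\pi^{-1}(0)$. The basins of these points are open, and $Y$ is connected. So $\pi^{-1}(0)$ is a single point $y_0$.

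The automorphism $e^{2\pi iE}$ preserves the finite map $\pi$, so it has finite order $\mu$. Thus
$$
\lambda\cdot y=e^{\mu(\log\lambda)E}(y)
$$
is an action of $\mathbb C^*$ on $Y$. Averaging over the unit circle gives coordinates at $y_0$ in which the action is $y_j\mapsto\lambda^{k_j}y_j$. The integers $k_j$ are positive, because every orbit tends to $y_0$ as $\lambda\to0$. For the same reason, these coordinates extend by equivariance to a biholomorphism $Y\to\mathbb C^n$.

Now $a(\lambda\cdot y)=\lambda^\mu a(y)$. So the components of $a$ are polynomials of weight $1$, if $y_j$ is given the weight $k_j/\mu$. Since $a$ vanishes only at $0$, some component contains a pure power $y_j^{m_j}$. Hence $k_j/\mu=1/m_j$, and $P$ has the form required in (0.1).

If $P(y)\le0$ for some $y\ne0$, then $\lambda\mapsto\Xi(\lambda\cdot y,i)$ would be a nonconstant bounded entire curve. So $P>0$ away from the origin.

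Finally, the map
$$
\omega=\frac{W-i}{W+i},\qquad z_j=y_j\Big(\frac2{W+i}\Big)^{1/m_j}
$$
is a biholomorphism of $\{\operatorname{Im}W>P(y)\}$ onto $\{|\omega|^2+P(z)<1\}$. This completes the proof of Theorem 1. ∎

## 5. Remarks

**(i)** When $\Omega$ is not pseudoconvex, the proof uses no $\bar\partial$-estimates. A single point with a negative Levi eigenvalue supplies all the boundary regularity that is needed. In particular, we never need to know that automorphisms extend to all of $\overline\Omega$, and we make no claim about the boundary behavior of the biholomorphism in Theorem 1.

**(ii)** Apart from Catlin's estimate in the pseudoconvex case, finite type is used in two places: in Lemma 1.2.1, and in the finite codimension of the ideal $I$. Section 1.3 up to and including the proof of Theorem 2 is independent of it. To settle the conjecture of Bedford and Pinchuk for all smooth boundaries, it now suffices to exclude orbit accumulation points of infinite type. That is not done here.
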